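# Symmetric power functoriality from a single CM point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Newton and Thorne that all symmetric powers of a non-CM holomorphic modular form of weight at least 2 are automorphic. The proof applies over any totally real field. It uses no automorphy lifting theorem for residually reducible representations.

## Introduction

**Context.** Langlands's functoriality principle predicts that a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2(\mathbf A_F)$ has a lifting $\mathrm{Sym}^{n-1}\pi$ to $\mathrm{GL}_n(\mathbf A_F)$, whose parameter at each place is the symmetric power of the parameter of $\pi$. The cases $n\le5$ are due to Gelbart–Jacquet, Kim–Shahidi and Kim. For holomorphic forms, Clozel and Thorne reached $n\le 9$. Newton and Thorne then treated every $n$: first for forms of level 1 and many ramified forms [NT21a], next for all newforms [NT21b], and finally, by a second argument, for Hilbert modular forms [NT26].

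Both of their arguments depend on the residually reducible automorphy lifting theorems of [Th15, ANT], and on level-raising theorems in rank $n$ which supply the hypotheses of these. The first also uses trianguline deformations on eigenvarieties and the structure of the 2-adic eigencurve. The second uses tensor product liftings and, through [Th24], Drinfeld uniformization and torsion vanishing for Shimura varieties.

**Results of this paper.** We prove the following theorem without any of these tools.

**Theorem A.** *Let $F$ be a totally real field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_2(\mathbf A_F)$ without CM. For every $n\ge2$, the lifting $\mathrm{Sym}^{n-1}\pi$ exists and is a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n(\mathbf A_F)$.*

A form of level 1 over $\mathbf Q$ has no CM, so this contains Theorems A and B of [NT21a].

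**Strategy.** We fix $n$ throughout; there is no induction on it. Theorem A is the combination of two statements.

**Theorem B.** *If $\mathrm{Sym}^{n-1}\pi$ exists for one $\pi$ as in Theorem A, then it exists for every such $\pi$ over the same field.*

We first move any two forms into one space of functions on a definite quaternion algebra, chosen so that all its residual representations have large image. An idempotent of its Hecke algebra is an orthogonal projection with integral entries, and this forces it to be 0 or 1. So any two eigenforms are joined by a chain of congruences. A standard lifting theorem crosses the congruences modulo large primes, and a short patching argument crosses the others.

**Theorem C.** *Every totally real field has a soluble totally real extension over which $\mathrm{Sym}^{n-1}\pi$ exists for some $\pi$ as in Theorem A.*

The symmetric power of a CM form restricts to a sum of $n$ characters. We vary it $p$-adically until the Frobenius eigenvalues $\phi_i$ at an auxiliary place of norm $q$ satisfy $t_i:=\phi_{i+1}-q\phi_i=0$ for every $i$. At this characteristic 0 point, the ordinary deformation space embeds in
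$$\{t_1y_1=\dots=t_{n-1}y_{n-1}=0\},$$
a union of $2^{n-1}$ smooth branches of the same dimension as the Hecke algebra. The Hecke algebra is therefore a union of branches. If it contained a branch on which $y_k=0$ but not the neighbouring branch on which $t_k=0$, then self-duality of automorphic forms would make the uniformizer $t_k$ a square up to a unit. So it contains the branch $t_1=\dots=t_{n-1}=0$. That branch contains the symmetric power of a non-CM Hida family.

**Earlier work.** We have not found in the literature either this argument at the CM point or the connectedness statement of Proposition 3.4. The other ideas are borrowed.

- The division into Theorems B and C, and the choice of a CM form as starting point, come from [NT21a]. Removing a sign in the multiplicity formula by quadratic base change comes from [NT21a, AT].
- Theorem 2.1 is a variant of [NT21b, Theorem 2.1] and has the same mechanism. We shorten the proof by working with forms that are Steinberg at $p$, and by using obstruction theory in the manner of Ramakrishna in place of patching for $\mathrm{GL}_2$. Letting the determinant vary when $p=2$ is a device of Kisin and Khare–Wintenberger.
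- Good dihedral primes come from [KW]. Chains of congruences were applied to functoriality by Dieulefait, and [DP] proposes obtaining them from Mazur's connectedness theorem [Ma]. Our positivity argument is modelled on Mazur's and on the Eichler–Kneser decomposition of definite lattices.
- Passing to a non-classical point where the level-raising condition holds exactly is an idea of [Th24]. The study of reducible points through Selmer groups follows Bellaïche–Chenevier [BC], and the group of signs in §5 appears in [Th15, ANT].

We share with both earlier proofs the use of [BLGGT] and of the vanishing of adjoint Selmer groups [NT23]. One input, the multiplicity formula for definite unitary groups, is used here for any number of cuspidal summands, where [NT21a] needs two. No result of [NT21a, NT21b, NT26, Th24] is used.

**Organization of this paper.** In §1 we state the results we quote. We prove Theorem B in §§2–3, and Theorems C and A in §§4–6.

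**Notation.** A soluble extension is a tower of cyclic extensions. Frobenius elements are geometric, $I_v$ is an inertia group, $q_v$ is the order of the residue field $k(v)$, and the cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$. Given $p$, we fix $\iota:\overline{\mathbf Q}_p\cong\mathbf C$ and a sufficiently large finite extension $L/\mathbf Q_p$, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. We write $r_\pi$ for the $p$-adic Galois representation attached to $\pi$.

A *form* is a representation $\pi$ as in Theorem A. It has *weight 2* if it has parallel weight 2 and trivial central character, so that $\det r_\pi=\epsilon^{-1}$. It is *Steinberg at $v$* if $\pi_v$ is the untwisted Steinberg representation; then $r_\pi|_{G_{F_v}}$ is an extension of $\epsilon^{-1}$ by $1$. We write $\pi\sim\pi'$ if the existence of $\mathrm{Sym}^{n-1}\pi$ is equivalent to that of $\mathrm{Sym}^{n-1}\pi'$.

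## 1. Hilbert modular forms and definite unitary groups

### Hilbert modular forms

Let $\pi$ be a form. The Zariski closure of $r_\pi(G_F)$ contains $\mathrm{SL}_2$, and for almost all $p$ the image of $\bar r_\pi$ contains a conjugate of $\mathrm{SL}_2(\mathbf F_p)$ [Di, Proposition 0.1]. By local-global compatibility, $\mathrm{Sym}^{n-1}\pi$ exists if and only if $\mathrm{Sym}^{n-1}r_\pi$ is automorphic for one choice of $p$ and $\iota$. This may be checked over a soluble totally real or CM extension [BLGGT, Lemma 2.2.2]. Soluble totally real extensions can be found with prescribed completions at finitely many finite places [CHT, Lemma 4.1.2].

**Theorem 1.1** ([BLGGT, Theorem 4.2.1]). *Let $p>2n+2$, and let $\pi,\pi'$ be forms such that $\bar r_\pi\cong\bar r_{\pi'}$ has image containing a conjugate of $\mathrm{SL}_2(\mathbf F_p)$. If $r_\pi$ and $r_{\pi'}$ are potentially diagonalizable above $p$, then $\pi\sim\pi'$.*

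Potential diagonalizability is preserved by restriction. It holds in the Fontaine–Laffaille range [BLGGT, Lemma 1.4.3] and for potentially Barsotti–Tate representations of dimension 2 [GK, Lemma 4.4.1].

**Theorem 1.2** ([BD, Théorème 3.2.2]). *Let $p\ge7$, and let $\bar\rho$ be the residual representation of a form, with determinant $\epsilon^{-1}$ and image containing a conjugate of $\mathrm{SL}_2(\mathbf F_p)$. For each finite $v$ let $\rho_v$ be a lift of $\bar\rho|_{G_{F_v}}$ of determinant $\epsilon^{-1}$, unramified for almost all $v$, and crystalline with Hodge–Tate weights $0,1$ if $v|p$. Then $\bar\rho$ arises from a cuspidal $\pi$ of weight 2 with the inertial type and monodromy of $\rho_v$ at every $v$. At the places $v\nmid p$ where $\rho_v$ is a non-split extension of $\epsilon^{-1}$ by $1$, we can take $\pi$ to be Steinberg.*

**Theorem 1.3** ([NT23, Theorem A, Example 2.34, Theorem 5.4]). *Let $E/F$ be a quadratic CM extension, and let $p$ be any prime.*

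1. *If $\pi$ is a form of weight 2 and $r=\mathrm{Sym}^{n-1}r_\pi|_{G_E}$ is automorphic, then $H^1_f(F,\mathrm{ad}\,r)=0$. Here complex conjugation acts by $X\mapsto-X^*$.*
2. *If $\pi$ is regular algebraic and cuspidal on $\mathrm{GL}_2(\mathbf A_F)$, with CM by $E\not\subset F(\zeta_{p^\infty})$, then $H^1_f(F,\mathrm{ad}^0r_\pi)=0$.*

In (1) the local components are generic, so $H^1_f=H^1_g$ locally. Thus $r$ has no non-trivial conjugate self-dual first-order deformation which is de Rham above $p$ and unramified almost everywhere.

### Definite unitary groups

Let $E/F$ be a quadratic CM extension, unramified at all finite places, in which the places above $p$ split. Let $G$ be the unitary group of the identity matrix of size $n$ over $\mathcal O_F$. If $v=ww^c$ splits, we identify $G(F_v)$ with $\mathrm{GL}_n(E_w)$. All our levels $U=\prod U_v$ are $G(\mathcal O_{F_v})$ at the inert finite places, and all our automorphic representations of $G$ have vectors fixed by these groups. We call $U$ *small* if it acts freely on $G(F)\backslash G(\mathbf A_F^\infty)$.

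**Theorem 1.4** ([La, Corollaire 5.3, Théorème 5.4]). *Every automorphic representation $\sigma$ of $G(\mathbf A_F)$ has a base change $\Pi_1\boxplus\dots\boxplus\Pi_r$ to $\mathrm{GL}_n(\mathbf A_E)$, with each $\Pi_i$ discrete and conjugate self-dual. Every regular algebraic, conjugate self-dual, cuspidal $\Pi$ which is unramified at the inert places arises in this way.*

So $\sigma$ has a semisimple Galois representation $r_\sigma$, with $r_\sigma^c\cong r_\sigma^\vee\epsilon^{1-n}$, satisfying local-global compatibility. If $r_\sigma$ is irreducible, the base change is cuspidal. If no two Hodge–Tate weights are consecutive, each $\Pi_i$ is cuspidal.

**Theorem 1.5** (multiplicity formula; [Mo], [CZ, Theorem 2.6]). *Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ be regular algebraic and unramified at the inert places, with each $\Pi_i$ cuspidal and conjugate self-dual. Let $\sigma$ be the unique irreducible representation of $G(\mathbf A_F)$, spherical at the inert finite places, whose local base changes are the components of $\Pi$. Then $\sigma$ has automorphic multiplicity $1$ if $\prod_v\eta_v=1$, and $0$ otherwise.*

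*Here $\eta_v$ is a character of $\{\pm1\}^r$. It depends only on the $\Pi_{i,v}$ and on the localizations of a fixed Whittaker datum and pure inner twist. It is trivial if $v$ splits, or if $v$ is finite and these two data are unramified at $v$.*

The general classification rests on the weighted fundamental lemma, for which see [HD]. For our groups the relevant trace identity is [La, Théorème 5.1], which does not involve that lemma.

**Corollary 1.6.** *There is a finite set $S_0$ of places of $F$ with the following property. Let $F'/F$ be totally real and quadratic, split at $S_0$ and unramified at the places inert in $E$. Let $\Pi$ be a regular algebraic sum of $n$ everywhere unramified conjugate self-dual Hecke characters of $E$. Then $\Pi_{EF'}$ is the base change of an automorphic representation of $G(\mathbf A_{F'})$ of level 1.*

*Proof.* Let $S_0$ consist of the infinite places and those where the two data ramify, and extend these data to $F'$. Then $\eta_v$ is trivial away from $S_0$, and the characters above $S_0$ occur in equal pairs. ∎

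We write $S(U)$ for the $\mathcal O$-valued functions on $G(F)\backslash G(\mathbf A_F^\infty)/U$, and $S^{\rm ord}(U)$ for the ordinary part [Ge, §2]. If $\sigma$ is ordinary and $w|p$, then $r_\sigma|_{G_{E_w}}$ is upper triangular, and the weight and diamond operators determine its diagonal characters on inertia ([Ge], [Th15, Theorem 2.4]). In weight 0 and Iwahori level these characters are $1,\epsilon^{-1},\dots,\epsilon^{1-n}$.

# Part I: Propagating functorial liftings

## 2. Congruences modulo small primes

In this section we prove the following theorem. The prime $p=2$ is allowed.

**Theorem 2.1.** *Let $\pi_0,\pi_1$ be forms of weight 2, and put $\rho_i=r_{\pi_i}$. Suppose that:*

1. *The residual representations are isomorphic, with projective image conjugate to $\mathrm{PSL}_2(\mathbf F_{p^a})$ or $\mathrm{PGL}_2(\mathbf F_{p^a})$, where $p^a>2n+9$.*
2. *Both forms are Steinberg on a set $\Sigma$ containing the places above $p$, and $\rho_i(I_v)$ is finite for $v\notin\Sigma$.*

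*Then $\pi_0\sim\pi_1$.*

After conjugation, $\rho_{01}=(\rho_0,\rho_1)$ is a representation over $\mathcal O\times_k\mathcal O$. Let $\bar\rho$ be its reduction. We join $\rho_0$ to $\rho_1$ by an irreducible family, first locally and then globally to any given order.

**Lemma 2.2.** *After a soluble totally real base change, the $\rho_i$ are unramified outside $\Sigma$, and we can find:*

1. *a quadratic CM extension $E/F$, unramified at the finite places, and a finite set $S\supsetneq\Sigma$ of finite places split in $E$, such that the $S$-class groups of $E$ and $F$ are trivial;*
2. *a complete Noetherian local domain $A$ with a surjection of $\mathcal O$-algebras $A\to\mathcal O\times_k\mathcal O$;*
3. *for $v\in S$ or $v|\infty$, a lift $\rho_v$ of $\rho_{01}|_{G_{F_v}}$ to $A$ of determinant $\epsilon^{-1}$, which for $v|p$ is an extension of $\epsilon^{-1}$ by $1$ over $\mathrm{Frac}\,A$.*

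*Proof.* For $v\in\Sigma$, write $\rho_i|_{G_{F_v}}=g_i\left(\begin{smallmatrix}1&b_i\\0&\epsilon^{-1}\end{smallmatrix}\right)g_i^{-1}$ with $g_i\in\mathrm{SL}_2(\mathcal O)$. Using elementary matrices, choose $g(s)\in\mathrm{SL}_2(\mathcal O[s])$ with $g(i)=g_i$ for $i=0,1$. The representation
$$g(s)\begin{pmatrix}1&(1-s)b_0+sb_1\\0&\epsilon^{-1}\end{pmatrix}g(s)^{-1}$$
has entries of degree at most $d$ in $s$, for some $d$. It is trivial modulo $\varpi^{d+1}$ on an open subgroup. On this subgroup, the substitution $s=T/\varpi$ gives a lift of $\rho_{01}$ along the surjection $\mathcal O[[T]]\to\mathcal O\times_k\mathcal O$, $T\mapsto(0,\varpi)$.

Choose an imaginary quadratic field split at the primes below $\Sigma$. Make a soluble base change which shrinks the decomposition groups at $\Sigma$ into these open subgroups, and which kills the ramification of this quadratic field and of the $\rho_i$ outside $\Sigma$. The local lifts transfer to conjugate places, since $\mathrm{GL}_2(\mathcal O[[T]])$ surjects onto $\mathrm{GL}_2(\mathcal O\times_k\mathcal O)$. Let $E$ be the compositum of $F$ with the quadratic field. Split primes generate the class group of $E$, which surjects onto that of $F$, so $S$ exists. For $v\in S-\Sigma$, take any unramified lift to $\mathcal O[[T]]$ of determinant $\epsilon^{-1}$.

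For $v|\infty$, let $A_v$ be the completion at $\bar\rho(c_v)$ of the scheme of matrices of trace $0$ and determinant $-1$. It is $\mathcal O$-flat, and its special fibre is either formally smooth or a quadric cone of rank 3 completed at its vertex. Let $A$ be the completed tensor product of $\mathcal O[[T]]$ and the $A_v$. It is $\mathcal O$-flat, and $A/\varpi$ is the completion of a graded domain at its vertex. So $A$ is a domain. ∎

**Lemma 2.3.** *There is an $h$ such that for every $m\ge1$ there is a set $Q$ of $h$ places outside $S$ with the following properties.*

1. *Each $v\in Q$ splits completely in $E_m=E(\zeta_{p^m},(\mathcal O_{E,S}^\times)^{1/p^m})$.*
2. *For $v\in Q$, the eigenvalues of $\mathrm{Sym}^{n-1}\bar\rho(\mathrm{Frob}_v)$ are distinct.*
3. *Every class in $H^1(G_{F,S},\mathrm{ad}\,\bar\rho(1))$ which is trivial at $Q$ comes from the scalars $H^1(G_{F,S},k(1))$.*

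*Proof.* Let $h$ be the number of classes $\kappa$ not coming from the scalars. For each of them we find infinitely many $v$ satisfying (1) and (2) at which $\kappa$ is non-trivial.

Choose a soluble Galois extension $K/F$ containing $E_m$ such that $\bar\rho(G_K)$ is conjugate to $\Gamma=\mathrm{SL}_2(\mathbf F_{p^a})$. Let $K'/K$ be cut out by $\bar\rho$. We have $H^0(\Gamma,\mathrm{ad}/k)=H^1(\Gamma,\mathrm{ad}/k)=0$ [GHT, Corollary 9.4]. So the image of $\kappa$ in $H^1(G_{K'},\mathrm{ad}/k)$ is non-zero. Hence $\kappa(G_{K'})$ spans a non-scalar $\Gamma$-submodule of $\mathrm{ad}$, and every such submodule contains $\mathrm{ad}^0$.

Take $\gamma\in G_K$ mapping to a generator of the diagonal torus of $\Gamma$. Then $\mathrm{Sym}^{n-1}\bar\rho(\gamma)$ has distinct eigenvalues, and $(\gamma-1)\mathrm{ad}$ does not contain $\mathrm{diag}(1,-1)$. After multiplying $\gamma$ by an element of $G_{K'}$, we therefore have $\kappa(\gamma)\notin(\gamma-1)\mathrm{ad}$. Now apply the Chebotarev density theorem. ∎

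For $N\ge1$ put $A_N=A/\mathfrak m_A^N$. Choose $m\ge N$ such that $p^m$ kills $1+\mathfrak m_{A_N}$, and let $Q_N$ be a corresponding set $Q$. Fix a place $\tilde v$ of $E$ above each $v\in Q_N$.

**Proposition 2.4.** *There is a representation $r_N:G_{E,S\cup Q_N}\to\mathrm{GL}_2(A_N)$, with $r_N^c\cong r_N^\vee\epsilon^{-1}$, which lifts $\rho_{01}\bmod\mathfrak m_A^N$ and is conjugate to $\rho_v$ above each $v\in S$.*

*Proof.* Write $Q=Q_N$. Class field theory and Lemma 2.3(1) give the following fact over both $F$ and $E$.

(∗) Characters of exponent $p^m$ which are unramified outside $Q$, and trivial on the decomposition groups above $S$ and $\infty$, correspond bijectively to characters of $\prod_{w|Q}k(w)^\times$ of exponent $p^m$.

We first lift $\rho_{01}\bmod\mathfrak m_A^N$ to a representation $\rho$ of $G_{F,S\cup Q}$ over $A_N$, strictly equivalent to $\rho_v$ at $S$ and $\infty$. We proceed one small extension at a time. At $v\in Q$ any lift is a sum of two tame characters, and these lift further because $p^m\mid q_v-1$.

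By Poitou–Tate duality, the obstruction to a global lift with given local lifts at $S$, $Q$ and $\infty$ is a linear form on $H^1(G_{F,S\cup Q},\mathrm{ad}\,\bar\rho(1))$. We are free to change the lifts at $Q$, so only its restriction to the classes trivial at $Q$ matters. These come from $H^1(G_{F,S},k(1))=\mathcal O_{F,S}^\times\otimes k$, which itself consists of classes trivial at $Q$. The inclusion of the scalars is dual to the trace. So on this group the linear form is the obstruction to lifting $\det\rho$ to a character equal to $\epsilon^{-1}$ at $S$ and $\infty$. That obstruction vanishes by (∗).

Put $\delta=\epsilon\det\rho$. Let $\chi$ be the character of $G_E$ given by (∗) which agrees with $\delta$ on each $I_{\tilde v}$ and is unramified at each $\tilde v^c$. By uniqueness, $\chi\chi^c=\delta|_{G_E}$, and $\chi$ is trivial in any quotient of $A_N$ in which $\delta$ is. We take $r_N=\rho|_{G_E}\otimes\chi^{-1}$. ∎

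We now pass to rank $n$. Let $Q$ be empty or one of the $Q_N$. For $v\in Q$, fix a Frobenius lift $\phi_v$ at $\tilde v$ and an ordering $\alpha_{v,1},\dots,\alpha_{v,n}$ of the eigenvalues of $\mathrm{Sym}^{n-1}\bar\rho(\phi_v)$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^n$. It has $n$ tautological characters $\langle\cdot\rangle_j:I_{\tilde v}\to\Delta_Q$. Let $\mathfrak a$ denote the augmentation ideal.

Let $P_Q$ be the complete Noetherian local $\mathcal O[\Delta_Q]$-algebra classifying determinants $D$ of $G_{E,S\cup Q}$, in the sense of [Ch], which lift that of $\mathrm{Sym}^{n-1}\bar\rho$, satisfy $D^c=D^\vee\epsilon^{1-n}$, and have the following elements in their kernel:
$$(\gamma_1-1)(\gamma_2-\epsilon^{-1}(\gamma_2))\cdots(\gamma_n-\epsilon^{1-n}(\gamma_n))\qquad(\gamma_j\in I_w,\ w|p),\tag{2.1}$$
$$\gamma-\sum_j\langle\gamma\rangle_j\,e_{v,j}(\phi_v)\qquad(\gamma\in I_{\tilde v},\ v\in Q).\tag{2.2}$$
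Here the $e_{v,j}$ are the Lagrange interpolation polynomials for the roots of the characteristic polynomial of $\phi_v$, which exist by Hensel's lemma. Membership of the kernel is a closed condition [Ch, Lemma 1.19]. Since $\sum_je_{v,j}=1$, the element (2.2) becomes $\gamma-1$ modulo $\mathfrak a$. Therefore
$$P_Q/\mathfrak aP_Q=P_\emptyset.$$

The representations $\mathrm{Sym}^{n-1}\rho_i$ give points $x_i:P_\emptyset\to\mathcal O$. The representation $\mathrm{Sym}^{n-1}r_N$ gives a map $P_{Q_N}\to A_N$ lifting both modulo $\varpi^N$. Indeed, it is a sum of tame characters at each $\tilde v$, and (2.1) vanishes on $\mathrm{Sym}^{n-1}\rho_v$ because it does so over $\mathrm{Frac}\,A$.

*Proof of Theorem 2.1.* Suppose that $\mathrm{Sym}^{n-1}\pi_0$ exists. We first show that the local ring of $P_\emptyset$ at $\ker x_0$ is the field $L$. As $\mathrm{Sym}^{n-1}\rho_0|_{G_E}$ is absolutely irreducible, a tangent vector is a conjugate self-dual deformation of it to $L[\varepsilon]$ which kills (2.1) [Ch, Theorem 2.22]. The images of the right-hand partial products in (2.1) span a filtration, and inertia acts on its successive quotients by $1,\epsilon^{-1},\dots,\epsilon^{1-n}$. The deformation is thus ordinary, hence semistable [PR], hence trivial by Theorem 1.3(1).

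Choose a small level $U$ which is Iwahori at $\Sigma$ and hyperspecial outside $S$. Let $U(Q)\subset U$ have as its component at $\tilde v$ the kernel of the diagonal map from the Iwahori subgroup to $\Delta_Q$. Let $M_Q$ be the summand of $\mathrm{Hom}(S^{\rm ord}(U(Q)),\mathcal O)$ on which the unramified Hecke operators have the residual eigenvalues given by $\mathrm{Sym}^{n-1}\bar\rho$, and on which the $j$th $U$-operator at $\tilde v$ has residual eigenvalue $\alpha_{v,1}\cdots\alpha_{v,j}$. It is free over $\mathcal O[\Delta_Q]$, since $U$ is small.

Suppose that $\sigma$ contributes to $M_Q$. The $\alpha_{v,j}$ are distinct and $q_v\equiv1\bmod p$, so $\sigma_{\tilde v}$ is an irreducible tame principal series. It contributes a single line, on which $\Delta_Q$ acts through its $n$ inducing characters in the chosen order. So $r_\sigma$ defines a point of $P_Q$. The ring $P_Q$ is topologically generated by $\Delta_Q$ and by the coefficients of characteristic polynomials of Frobenius elements, so it acts on $M_Q$. The same description shows that $(M_Q/\mathfrak a)[1/p]\cong M_\emptyset[1/p]$ as $P_\emptyset$-modules. By Theorem 1.4, $x_0$ lies in the support of $M_\emptyset$, the Steinberg representation being ordinary in weight 0.

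Put $\mathcal O_\infty=\mathcal O[[\mathbf Z_p^{nh}]]$, and choose surjections $\mathbf Z_p^{nh}\to\Delta_{Q_N}$. Fix a surjection $\mathcal O[[Z_1,\dots,Z_g]]\to P_\emptyset$, and lift it to surjections $B=\mathcal O_\infty[[Z_1,\dots,Z_g]]\to P_{Q_N}$ with kernels $J_N$. Choose bases of the modules $M_{Q_N}$, which all have the same rank. Pass to a subsequence along which the ideals $J_N$, the matrices of the $Z_i$ on $M_{Q_N}$, and the maps $B\to A_N$ are eventually constant modulo each power of the maximal ideal. In the limit we obtain:

- a quotient $P_\infty$ of $B$ with $P_\infty/\mathfrak a=P_\emptyset$;
- a $P_\infty$-module $M_\infty$, finite free over $\mathcal O_\infty$, such that each element of $P_\emptyset$ has the same characteristic polynomial on $M_\infty/\mathfrak a$ as on $M_\emptyset$;
- a map $\beta:P_\infty\to A$ through which $x_0$ and $x_1$ both factor.

In particular, $x_i$ lies in the support of $M_\infty$ if and only if it lies in that of $M_\emptyset$.

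By the first paragraph, the completion of $P_\infty$ at $\ker x_0$ is a quotient of the completion of $\mathcal O_\infty$ at $\mathfrak a$. The completion of $M_\infty$ at $\ker x_0$ is non-zero and free over the latter ring, so it is faithful over the former. Thus $\mathrm{Ann}(M_\infty)$ is killed by an element outside $\ker x_0$. Since $A$ is a domain, it follows that
$$\mathrm{Ann}(M_\infty)\subset\ker\beta\subset\ker x_1.$$
So $\mathrm{Sym}^{n-1}\rho_1|_{G_E}\cong r_\sigma$ for some $\sigma$. This representation is irreducible, and hence $\mathrm{Sym}^{n-1}\pi_1$ exists. ∎

## 3. A connected Hecke algebra

In this section we prove Theorem B. Let $\pi,\pi'$ be forms over $F$, and let $\Sigma$ be the set of places above the primes at most $2n+2$.

**Lemma 3.1.** *In proving $\pi\sim\pi'$, we may assume that $[F:\mathbf Q]$ and $|\Sigma|$ are even, and that both forms have weight 2, are Steinberg at $\Sigma$, and are unramified elsewhere.*

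*Proof.* Choose $p>2n+2$ so large that both forms are in the Fontaine–Laffaille range and have residual image containing a conjugate of $\mathrm{SL}_2(\mathbf F_p)$. After a soluble totally real base change, both residual representations have determinant $\epsilon^{-1}$, are unramified, and are locally trivial at $\Sigma$ and above $p$. A further quadratic extension split at $\Sigma$ arranges the parities. Apply Theorem 1.2 with the local lift $1\oplus\epsilon^{-1}$ above $p$, a non-split extension of $\epsilon^{-1}$ by $1$ at $\Sigma$, and unramified lifts elsewhere. The resulting representations have no CM, being Steinberg somewhere, and Theorem 1.1 applies. ∎

We now keep $F$ fixed. Let $\Omega$ consist of $\Sigma$, the infinite places, and the places above the primes ramified in $F$. Let $Y$ be a non-empty finite set of places outside $\Omega$ which generates the narrow class group.

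**Lemma 3.2.** *There are places $v_1,v_2\notin\Omega\cup Y$, and characters $\xi_i$ of $\mathbf F_{q_{v_i}^2}^\times$ of prime order $l_i\mid q_{v_i}+1$, with the following properties.*

1. *The $l_i$ and the residue characteristics $p_i$ of the $v_i$ are four distinct primes. Each $l_i$ exceeds $2n+10$, and exceeds $q_v+1$ for all $v\in Y$. Each $l_i$ is unramified in $F$.*
2. *If $\{i,j\}=\{1,2\}$, then $v_i$ splits in every quadratic extension of $F$ unramified outside $\Omega\cup\{v_j\}$.*
3. *Let $\mathcal F$ be the set of forms of weight 2 which are Steinberg at $\Sigma$, of inertial type $\xi_i\oplus\xi_i^{-1}$ at $v_i$, and unramified elsewhere. Then each of $\pi,\pi'$ is equivalent under $\sim$ to a member of $\mathcal F$.*

*Proof.* Choose a large prime $l=l_1$ which splits in the coefficient fields of $\pi$ and $\pi'$, so that both residual images are $\mathrm{GL}_2(\mathbf F_l)$. Let $K/F(\zeta_l)$ be cut out by the two projective representations. Its Galois group is a subdirect product of two copies of $\mathrm{PSL}_2(\mathbf F_l)$, so is perfect. Hence $K$ is linearly disjoint from the compositum $K_\Omega$ of the quadratic extensions of $F$ unramified outside $\Omega$.

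Choose $v_1$, of large residue characteristic, which splits in $K_\Omega$ and whose Frobenius in $K$ is a complex conjugation. Then $q_{v_1}\equiv-1\bmod l$, and both residual Frobenius elements have trace 0. They have a local lift of determinant $\epsilon^{-1}$ in which inertia acts by $\mathrm{diag}(\xi_1,\xi_1^{-1})$ and Frobenius by $\left(\begin{smallmatrix}0&-q_{v_1}\\1&0\end{smallmatrix}\right)$. By Theorems 1.2 and 1.1, we can replace $\pi,\pi'$ by forms of this type at $v_1$, leaving the other local conditions unchanged. Repeat with a larger prime $l_2$, and with $\Omega\cup\{v_1\}$ in place of $\Omega$.

It remains to prove (2) for $i=1$. Since $v_1$ splits in $K_\Omega$, class field theory gives $b\in F^\times$ which is a square at $\Omega$, has odd valuation at $v_1$, and has even valuation elsewhere. The place $v_2$ splits in $F(\sqrt b)$, so $b$ is a square at $v_2$. If $\eta$ is a quadratic Hecke character unramified outside $\Omega\cup\{v_2\}$, the product formula now gives $\eta_{v_1}(b)=1$. So $\eta_{v_1}=1$. ∎

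**Lemma 3.3.** *Every member of $\mathcal F$ has a residual representation as in Theorem 2.1(1), for every $p$ and $\iota$.*

*Proof.* Choose $i$ with $p\ne l_i,p_i$, and let $j$ be the other index. The restriction to $G_{F_{v_i}}$ is irreducible, with projective image dihedral of order $2l_i$. By Dickson's classification, the global projective image is either dihedral or of the required kind, with $p^a\ge l_i-1$.

Suppose that it is dihedral, and let $K/F$ correspond to the cyclic subgroup of index 2. Then $v_i$ is inert in $K$. A place $v\notin\Omega\cup\{v_j\}$ can ramify in $K$ only if $v|p$. In that case $p\ge7$, the field $F_v$ is unramified, and the representation is crystalline with weights $0,1$. By Fontaine–Laffaille theory, the ratio of the two tame inertial characters is a fundamental character of some level $f$, raised to a power $\sum_{u<f}\pm p^u$. Twice this exponent is non-zero and smaller than $p^f-1$ in absolute value. So the projective image of $I_v$ is cyclic of order greater than 2, and $K$ is unramified at $v$. This contradicts Lemma 3.2(2). ∎

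**Proposition 3.4.** *Any two members of $\mathcal F$ are joined by a chain in $\mathcal F$ whose consecutive terms have isomorphic residual representations for some $p$ and $\iota$.*

*Proof.* Let $\mathcal D$ be the totally definite quaternion algebra with finite ramification set $\Sigma\cup\{v_1,v_2\}$. Let $W\subset\widehat{\mathcal D}^\times$ be generated by the centre, the units of a maximal order, and the groups $\mathcal D_v^\times$ for $v\in\Sigma$. The characters $\xi_i$ of the residue fields of the $\mathcal D_{v_i}$ define a character $\xi$ of $W$, trivial on the centre and at the other places.

Let $S_\xi$ be the space of complex functions on $\mathcal D^\times\backslash\widehat{\mathcal D}^\times$ which transform under $W$ by $\xi$. The Hecke operators $T_v$ at the unramified places are self-adjoint for the Petersson product. By the Jacquet–Langlands correspondence, their systems of eigenvalues are exactly those of the members of $\mathcal F$.

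The stabilizers of the points of the finite set $X=\mathcal D^\times\backslash\widehat{\mathcal D}^\times/W$ are finite modulo $F^\times$. Their orders are prime to $l_1l_2$, because $[F(\zeta_{l_i}):F]>2$. So $S_\xi$ has an orthogonal basis $(\delta_x)_{x\in X}$, where $\delta_x$ is supported on $x$ and takes the value 1 at a representative.

The matrix entry $T_v(x,y)$ is a sum of $l_1l_2$th roots of unity, one for each of the $q_v+1$ neighbours of $x$ at $v$ which equals $y$. For $v\in Y$, such a sum is non-zero unless it is empty. To see this, write it as $\sum_{0\le j<l_2}c_j\zeta_{l_2}^j$, where each $c_j$ is a sum of $l_1$th roots of unity. There are fewer than $l_2$ terms, so some $c_j$ is empty. Vanishing would force all the $c_j$ to be equal, and hence zero. But a non-empty sum of fewer than $l_1$ such roots is non-zero modulo $1-\zeta_{l_1}$.

Let $\mathbf T$ be the algebra generated by the $T_v$ over the integers of a number field containing $\zeta_{l_1l_2}$ and all the eigenvalues. The irreducible components of $\mathrm{Spec}\,\mathbf T$ correspond to the members of $\mathcal F$, and two of them meet exactly when the forms are congruent. We must therefore show that an idempotent $e\in\mathbf T$ is 0 or 1.

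The operator $e$ is an orthogonal projection, so its diagonal entries lie in $[0,1]$. So do their Galois conjugates, since a conjugate of $e$ is an idempotent in the Hecke algebra of a conjugate of $\xi$. These entries are algebraic integers, so they are 0 or 1. Thus $e\delta_x=e_x\delta_x$, with $e_x\in\{0,1\}$. As $e$ commutes with $T_v$, we have $e_x=e_y$ whenever $x,y$ are neighbours at some $v\in Y$. By strong approximation and the choice of $Y$, the graph formed by these neighbour relations is connected. So $e_x$ is constant. ∎

*Proof of Theorem B.* By Lemma 3.2 and Proposition 3.4, it suffices to treat two members of $\mathcal F$ which are congruent modulo a prime above $p$. Their residual image is large, by Lemma 3.3. If $p\le2n+2$, we apply Theorem 2.1. Otherwise both are potentially Barsotti–Tate above $p$, and we apply Theorem 1.1. ∎

# Part II: Raising the level at a CM point

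We now construct one form whose symmetric power exists. The only property of automorphic forms that we need beyond §1 and Hida theory is the self-duality proved in §4.

## 4. Self-duality of ordinary forms

Let $E/F$ and $G$ be as in §1, and suppose that $p>2n+2$ splits completely in $E$. Let $\widetilde S_p$ contain one place of $E$ above each $p$-adic place of $F$. Let $v_0=w_0w_0^c$ be a split place prime to $p$, of norm $q$. For $m\ge1$, let $U_m$ be the level which consists of the matrices that are upper unipotent modulo $p^m$ at $\widetilde S_p$, is the Iwahori subgroup $\mathrm{Iw}$ at $w_0$, and is $G(\mathcal O_{F_v})$ elsewhere. It is small, since its component at $p$ is torsion-free. Put
$$M^{\rm ord}=\varprojlim_m\mathrm{Hom}(S^{\rm ord}(U_m),\mathcal O),\qquad \Lambda=\mathcal O\Big[\Big[\prod_{w\in\widetilde S_p}(1+p\mathbf Z_p)^n\Big]\Big].$$
Let $\mathbf T^{\rm ord}$ be the $\Lambda$-algebra generated by the diamond operators and the unramified Hecke operators at split places.

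Hida theory [Ge, §2] gives the following facts. The module $M^{\rm ord}$ is finite free over $\Lambda$, and its coinvariants at level $m$ are the $m$th term of the limit. Its specialization at any dominant algebraic weight is dual to the classical ordinary forms of that weight and of level $U_1$. The algebra $\mathbf T^{\rm ord}$ is reduced, and its classical points are Zariski dense.

We use the Bernstein presentation of the Iwahori–Hecke algebra at $w_0$ [Lu]. Its generators are $T_1,\dots,T_{n-1}$ and commuting invertible elements $X_1,\dots,X_n$. Here $X_j\cdots X_n$ is a power of $q$ times $[\mathrm{Iw}\,z_j\,\mathrm{Iw}]$, where the diagonal matrix $z_j$ has entries 1 before position $j$ and a uniformizer from position $j$ on. We have $(T_j-q)(T_j+1)=0$ and $T_jX_jT_j=qX_{j+1}$, and $T_j$ commutes with the other $X_i$. The polynomial $\prod(X-X_j)$ acts on $\sigma_{w_0}^{\rm Iw}$ as the characteristic polynomial of $r_\sigma(\mathrm{Frob}_{w_0})$.

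Put $\tau_j=T_jX_j-X_jT_j$, and let $s_j$ be the transposition $(j,j+1)$. The relations give
$$\tau_jX_i=X_{s_j(i)}\tau_j,\qquad\tau_j^2=(qX_j-X_{j+1})(qX_{j+1}-X_j).\tag{4.1}$$
The transposed operators on $M^{\rm ord}$ also satisfy (4.1).

**Proposition 4.1.** *There is a perfect $\Lambda$-bilinear pairing on $M^{\rm ord}$ for which $\mathbf T^{\rm ord}$ and the $X_j$ are self-adjoint, and the $\tau_j$ are skew-adjoint.*

*Proof.* Let $U'_m\subset U_m$ be obtained by using the principal congruence subgroup modulo $p^m$ at $\widetilde S_p$. Let $z=\mathrm{diag}(p^{n-1},\dots,p,1)$ at each place of $\widetilde S_p$. The trace $S(U'_m)\to S(U_m)$ intertwines $[U'_mzU'_m]$ and $[U_mzU_m]$. Its composites with $[U'_mz^mU_m]$, in the two orders, are the $m$th powers of these operators. So it identifies the ordinary parts, compatibly with all our operators, and we may work at level $U'_m$.

Complex conjugation of matrix entries is an automorphism $g\mapsto\bar g$ of $G$, equal to $g\mapsto{}^tg^{-1}$ at the split places. Giving $U'_m$ volume 1, put
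$$\langle f,f'\rangle=\int_{G(F)\backslash G(\mathbf A_F^\infty)}f(g)f'(\bar g)\,dg.$$
Conjugation preserves $U'_m$, except that it replaces $\mathrm{Iw}$ by ${}^t\mathrm{Iw}$. Averaging from level ${}^t\mathrm{Iw}$ to level $\mathrm{Iw}$ is invertible over $\mathcal O$, because up to a translation and a power of $q$ it is a product of operators $T_j$. So the pairing is perfect on $S(U'_m)$. At a split place, the adjoint of translation by $g$ is translation by ${}^tg$. Hence the unramified Hecke operators, the diamond operators and $[U'_mzU'_m]$ are self-adjoint.

Let $e,e'$ be the idempotents of $\mathrm{Iw}$ and ${}^t\mathrm{Iw}$. An element $h$ of the Iwahori–Hecke algebra is self-adjoint provided that $e'h$ is invariant under transposition. If $h$ is the idempotent of the parahoric subgroup $\mathcal P=\mathrm{Iw}\cup\mathrm{Iw}\,s_j\mathrm{Iw}$, then $e'h$ is the uniform measure on ${}^t\mathrm{Iw}\cdot\mathcal P={}^t\mathcal P\cdot\mathcal P$. If $h=ez_je$, then $e'h=e'z_je$: the lower triangular part of $\mathrm{Iw}$ lies in ${}^t\mathrm{Iw}$, and its upper unipotent part lies in $z_j\mathrm{Iw}z_j^{-1}$. So the $T_j$ and $X_j$ are self-adjoint, and the $\tau_j$ are skew-adjoint.

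Pass to the ordinary part and dualize. The formula $\sum_\gamma\langle\gamma f,f'\rangle[\gamma^{-1}]$ turns this into a perfect pairing over the group ring that is the level $m$ quotient of $\Lambda$. So for each $j$, the set of pairings of the required kind on $M^{\rm ord}/\mathfrak m_\Lambda^j$ is finite and non-empty. The inverse limit of these sets is non-empty. ∎

## 5. The Steinberg branch

### Choice of the point

Let $F$ be totally real. After a soluble base change, the curve $y^2=x^3-x$ has good reduction everywhere, and $E=F(i)$ is unramified over $F$ at the finite places. Choose $p>2n+2$ split completely in $E$. The first cohomology of the curve is $\psi\oplus\psi^c$, where $\psi:G_E\to\mathbf Z_p^\times$ is unramified outside $p$ and $\psi\psi^c=\epsilon^{-1}$. Let $\widetilde S_p$ be the set of $p$-adic places at which $\psi$ is unramified.

The character $\theta=\psi/\psi^c$ equals $\epsilon$ on inertia at $\widetilde S_p$, and $\epsilon^{-1}$ on inertia at $\widetilde S_p^c$. For $s\in\mathbf Z_p$, put
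$$\theta_s=\theta\cdot(\theta^{p-1})^s,\qquad r_s=\mathrm{Sym}^{n-1}(\psi\oplus\psi\theta_s^{-1})=\bigoplus_{j=1}^n\psi^{n-1}\theta_s^{1-j}.$$
The reduction $\bar r$ is independent of $s$, and its $n$ characters are distinct on inertia at each $p$-adic place.

Replace $F$ by a quadratic extension, split at $p$, which satisfies Corollary 1.6 in ranks 2 and $n$. We can take $F(\sqrt l)$, for a prime $l$ split in $E$ and congruent to 1 modulo a sufficiently divisible integer. Then for each integer $s\ge0$ we have $r_s=r_\sigma$ for some $\sigma$ of level 1. This $\sigma$ is ordinary, since $r_s$ is a sum of crystalline characters.

For a character $\chi:G_E\to\mathbf Z_p^\times$ unramified outside $p$, let $\mathrm{Sel}(\chi)\subset H^1(E,\mathbf Q_p(\chi))$ consist of the classes which are unramified outside $p$ and trivial at $\widetilde S_p^c$.

**Lemma 5.1.** *There are $s\in\mathbf Z_p$ and a place $w_0\nmid p$ of $E$, split over $F$ and of norm $q$, such that $q$ generates $\mathbf F_p^\times$, $\theta_s(\mathrm{Frob}_{w_0})=q^{-1}$, and $\mathrm{Sel}(\theta_s^j)=0$ for $1\le j<n$.*

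*Proof.* The character $\theta^j$ is pure of weight 0, with Hodge–Tate weight $-j$ at $\widetilde S_p$ and $j$ at $\widetilde S_p^c$. So $\mathrm{Sel}(\theta^j)=H^1_f(E,\theta^j)$. This is a summand of $H^1_f(F,\mathrm{ad}^0\,\mathrm{Ind}\,\psi^j)$, and vanishes by Theorem 1.3(2).

The corresponding group with coefficients in $\mathbf Q_p/\mathbf Z_p$ is therefore killed by $p^{N-1}$ for some $N$. Since $\bar\theta^j$ is non-trivial at each $p$-adic place, the $p^N$-torsion of this group is the Selmer group with coefficients in $\mathbf Z/p^N$. That depends only on the character modulo $p^N$. Hence $\mathrm{Sel}(\theta_s^j)=0$ for all $s$ close enough to 0.

Take $\gamma$ in an inertia group at $\widetilde S_p$ such that $\theta(\gamma)=\epsilon(\gamma)$ topologically generates $\mathbf Z_p^\times$. Choose $w_0$ such that $(\theta,\epsilon)(\mathrm{Frob}_{w_0})$ is close to $(\theta,\epsilon)(\gamma)$. The equation $\theta_s(\mathrm{Frob}_{w_0})=\epsilon(\mathrm{Frob}_{w_0})$ then has a solution $s$ close to 0. ∎

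We fix these choices and a Frobenius lift $\phi$ at $w_0$.

### The deformation ring

Consider the lifts $r$ of $\bar r$ which are unramified outside $p,w_0,w_0^c$, satisfy
$${}^tr(\gamma^c)\,r(\gamma)=\epsilon^{1-n}(\gamma),\tag{5.1}$$
and stabilize, at each place of $\widetilde S_p$, a full flag lifting the standard one. This flag is unique, and its existence is a closed condition. We take lifts up to conjugation by orthogonal matrices congruent to 1. The symmetric matrix $b=r(\phi)+{}^tr(\phi)$ has residually distinct eigenvalues, so each class has a unique representative for which $b$ is diagonal.

Let $R$ be the complete Noetherian local $\mathcal O$-algebra carrying the universal such representative. The inertial characters of the flags make $R$ a $\Lambda$-algebra; we normalize this structure to agree with Hida theory at classical points. The group $H=\{\pm1\}^n$ of diagonal matrices acts on $R$ by conjugating $r$. Put $P=R^H$. It is a Noetherian $\Lambda$-algebra, over which $R$ is finite. Let $x:R\to\mathcal O$ be the $H$-invariant point given by $r_s$.

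Let $\mathbf T$ and $M$ be the localizations of $\mathbf T^{\rm ord}$ and $M^{\rm ord}$ at the maximal ideal determined by $\bar r$ and its standard flags.

**Lemma 5.2.** *The ring $P$ is topologically generated over $\Lambda$ by traces. There is a surjection $P\to\mathbf T$ compatible with traces, through which $x|_P$ factors.*

*Proof.* Let $P'\subset P$ be the closed $\Lambda$-subalgebra generated by traces. By (5.1), $b$ lies in the span of $r(G_E)$. As $p>n$, Hensel's lemma shows that the diagonal matrix units are polynomials in $b$ over $P'$. Hence $P'$ contains every cyclic product $r_{i_1i_2}(\gamma_1)\cdots r_{i_mi_1}(\gamma_m)$.

The matrix entries generate $R$ topologically. A monomial in them is $H$-invariant exactly when the graph with an edge $\{i,j\}$ for each factor $r_{ij}$ has all its degrees even, that is, is a union of cycles. Equation (5.1) lets us reverse any edge. So $P'=P$.

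At a classical point of $\mathbf T$, the characters of $\bar r$ being distinct and conjugate self-dual, we can conjugate $r_\sigma$ to a lift satisfying (5.1) [CHT, Lemmas 2.1.5, 2.1.7]. This gives a point of $R$. The product of these points maps $P$ onto $\mathbf T$. Finally, the points of $P$ given by $r_{s'}$ depend continuously on $s'$, and factor through $\mathbf T$ for $s'\in\mathbf Z_{\ge0}$. So they do for $s'=s$. ∎

Let $\phi_1,\dots,\phi_n\in P$ be the eigenvalues of $r(\phi)$, ordered like the characters of $\bar r$, and put $t_i=\phi_{i+1}-q\phi_i$. Then $x(t_i)=0$. A hat will denote localization and completion at the kernel of $x$. Thus $\widehat\Lambda$ is a power series ring over $L$ in $d=n[F:\mathbf Q]$ variables, and $\widehat P=\widehat R^H$.

**Proposition 5.3.** *There is a surjection, sending each $t_i$ to $t_i$,*
$$L[[z_1,\dots,z_{d-n+1},t_1,\dots,t_{n-1},y_1,\dots,y_{n-1}]]/(t_1y_1,\dots,t_{n-1}y_{n-1})\longrightarrow\widehat P.$$

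*Proof.* The group $r(I_{w_0})$ is pro-$p$, so is generated by the image of a tame generator. Let $N\in M_n(\widehat R)$ be the logarithm of this image. Write it in the eigenbasis of $r(\phi)$ whose $j$th vector has $j$th coordinate 1. The relation $r(\phi)Nr(\phi)^{-1}=q^{-1}N$ says that $(\phi_j-q\phi_i)N_{ij}=0$. So only the entries $N_i=N_{i,i+1}$ can be non-zero, and $t_iN_i=0$. An element $(a_j)\in H$ multiplies $N_i$ by $a_ia_{i+1}$.

We claim that $\widehat R$ is a quotient of $\widehat\Lambda[[N_1,\dots,N_{n-1}]]$. A tangent vector killing the $N_i$ and the maximal ideal of $\widehat\Lambda$ is a lift $(1+\varepsilon\kappa)r_s$, unramified outside $p$. By (5.1), $\kappa_{ji}(\gamma^c)=-\kappa_{ij}(\gamma)$. Each $\kappa_{ii}$ is a homomorphism to $L$ which is unramified at $\widetilde S_p$, hence everywhere, so is zero. For $i<j$, the flags show that $\kappa_{ji}$ is a coboundary at $\widetilde S_p$. So the class of $\kappa_{ij}$ lies in $\mathrm{Sel}(\theta_s^{j-i})\otimes L=0$. Thus $\kappa$ is the coboundary of an antisymmetric matrix, and the tangent vector is zero. This proves the claim.

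Taking invariants, we find that $\widehat P$ is generated over $\widehat\Lambda$ by the elements $y_i=N_i^2$. So the cotangent space of $\widehat P/(y_1,\dots,y_{n-1})$ has dimension at most $d$. It remains to see that the $t_i$ are linearly independent in it. Multiply the $j$th character of $r_s$ by $1+\varepsilon c_j\log\theta_s$, with $c_j\in\mathcal O$. This tangent vector kills the $y_i$, and sends $t_i$ to $\varepsilon(c_{i+1}-c_i)$ times a non-zero constant. ∎

We can now prove the main result of Part II.

**Theorem 5.4.** *Every prime $\mathfrak p$ of $P$ with $(t_1,\dots,t_{n-1})\subset\mathfrak p\subset\ker x$ lies in $\mathrm{Spec}\,\mathbf T$. Some minimal prime of $\mathbf T$ is of this kind.*

*Proof.* The source of the map in Proposition 5.3 has irreducible components
$$Z_I=\{t_i=0\text{ for }i\in I,\ y_i=0\text{ for }i\notin I\},\qquad I\subset\{1,\dots,n-1\}.$$
Each is regular of dimension $d$. The ring $\widehat{\mathbf T}$ is non-zero and reduced, and is finite and torsion-free over $\widehat\Lambda$. So its spectrum is the reduced union of a non-empty set of the $Z_I$. By flatness of completion, both assertions will follow if $Z_{\{1,\dots,n-1\}}$ occurs. Suppose that it does not. Then there are $I$ and $k\notin I$ such that $Z_I$ occurs and $Z_{I\cup\{k\}}$ does not.

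Let $\mathfrak q$ be the generic point of the intersection of these two components. It lies on no other component. So $V=\widehat{\mathbf T}_{\mathfrak q}$ is a discrete valuation ring, and **$t_k$ is a uniformizer of $V$**.

On $M$ we have $\prod(X-X_j)=\prod(X-\phi_j)$, as can be checked at classical points. The $\phi_j$ are residually distinct. So $M=\bigoplus_{u\in S_n}M_u$, where $X_j$ acts on $M_u$ by $\phi_{u(j)}$. These summands are orthogonal for the pairing of Proposition 4.1.

Each $M_u$ has rank at most 1 on each irreducible component of $\mathrm{Spec}\,\mathbf T$. Indeed, every component has a classical point at which no two Hodge–Tate weights are consecutive. By Theorem 1.5, such a point comes from a single $\sigma$, of multiplicity 1. The ordinary part of $\sigma_p$ is a line. The joint eigenspaces of the $X_j$ on $\sigma_{w_0}^{\rm Iw}$ have dimension at most 1, because the parameters of $\sigma_{w_0}$ are distinct. So the fibre of $M_u$ at this point has dimension at most 1.

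The modules $V_u=M_u\otimes_{\mathbf T}V$ are torsion-free, since $M$ is free over $\Lambda$. They are therefore free of rank at most 1, and they are not all zero. Put $\omega=\mathrm{Hom}_{\widehat\Lambda}(\widehat{\mathbf T},\widehat\Lambda)$. Proposition 4.1 identifies $\widehat M$ with $\mathrm{Hom}_{\widehat{\mathbf T}}(\widehat M,\omega)$, and $\omega_{\mathfrak q}$ is torsion-free of rank 1 over $V$. We obtain a perfect $V$-valued pairing on each $V_u$, for which the $\tau_j$ are skew-adjoint.

By (4.1), $\tau_j$ maps $V_u$ to $V_{us_j}$. If $\{u(j),u(j+1)\}=\{i,i+1\}$, then $\tau_j^2$ acts on $V_u$ as a unit times $t_i$. If $u(j)$ and $u(j+1)$ are not consecutive, it acts as a unit. In particular, if $V_u\neq0$, we may interchange an entry at most $k$ with an adjacent entry greater than $k$, and the new summand is still non-zero. So we can find $u$ and $j$ such that $\{u(j),u(j+1)\}=\{k,k+1\}$ and both $V_u$ and $V_{us_j}$ have rank 1.

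Let $f,f'$ generate these two modules, and write $\tau_jf=af'$. Then
$$a^2\langle f',f'\rangle=\langle\tau_jf,\tau_jf\rangle=-\langle f,\tau_j^2f\rangle=(\text{unit})\cdot t_k\,\langle f,f\rangle.$$
Both $\langle f,f\rangle$ and $\langle f',f'\rangle$ are units. So the uniformizer $t_k$ has even valuation, a contradiction. ∎

## 6. Proof of the main theorem

*Proof of Theorem C.* We use the constructions of §5 in ranks 2 and $n$, with the same $s$ and $w_0$, and indicate the rank by a subscript.

By Theorem 5.4, $\mathbf T_2$ has a minimal prime which contains $t_1$ and lies in $\ker x_2$. Choose a prime of $R_2$ above it, and let $C$ be the quotient. This is a domain, finite over $\Lambda_2$ and containing it. By going-up, $x_2$ factors through $C$, since $\ker x_2$ is $H$-invariant and so is the only prime above its contraction to $P_2$. Let $\rho_C$ be the resulting representation over $C$.

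In the basis $\binom{n-1}{j}^{1/2}e_1^{n-1-j}e_2^j$, the symmetric power commutes with transposition. So $\mathrm{Sym}^{n-1}\rho_C$ defines a map $R_n\to C$ through which $x_n$ factors. This map kills every $t_i$, because $\phi_2=q\phi_1$ for $\rho_C$. By Theorem 5.4, the map $P_n\to C$ factors through $\mathbf T_n$.

Specialize $\rho_C$ at a $\overline{\mathbf Q}_p$-point above weight 0, obtaining $\rho$. Then $\mathrm{Sym}^{n-1}\rho$ also has weight 0. By Hida theory, there are automorphic representations $\sigma_2,\sigma_n$ with
$$\rho^{\rm ss}\cong r_{\sigma_2},\qquad(\mathrm{Sym}^{n-1}\rho)^{\rm ss}\cong r_{\sigma_n}.$$

The base change $\Pi$ of $\sigma_2$ is not one-dimensional, since $\bar\theta\ne\bar\epsilon^{\pm1}$. So it is a sum of unitary cuspidal representations, and $\Pi_{w_0}$ is generic. The Frobenius eigenvalues at $w_0$ have ratio $q$, so $\Pi_{w_0}$ is a twist of the Steinberg representation. Hence $\Pi$ is cuspidal.

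The character $\delta=\epsilon\det\rho$ has Hodge–Tate weights 0, is residually trivial, and satisfies $\delta\delta^c=1$. It therefore has $p$-power order. The twist $\rho'=\rho^{\rm ss}\otimes\delta^{-1/2}$ is conjugate self-dual of determinant $\epsilon^{-1}$, so $\rho'^c\cong\rho'$. By quadratic descent, $\rho'\cong r_\pi|_{G_E}$ for a regular algebraic cuspidal $\pi$ over $F$. This $\pi$ has no CM, since it is a twist of the Steinberg representation at the place below $w_0$.

Consequently $r_{\sigma_n}$, which is a finite order twist of $\mathrm{Sym}^{n-1}r_\pi|_{G_E}$, is irreducible. So the base change of $\sigma_n$ is cuspidal, and $\mathrm{Sym}^{n-1}\pi$ exists. ∎

*Proof of Theorem A.* Let $F'/F$ be the extension given by Theorem C. By Theorem B over $F'$, the symmetric power of the base change of $\pi$ exists. Soluble descent gives the result over $F$. ∎
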